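\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tord}{\operatorname{tord}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Bi-Lipschitz classification of semialgebraic surfaces]{Outer and inner bi-Lipschitz classification of semialgebraic surfaces with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{bi-Lipschitz classification, semialgebraic surfaces, outer distance}
\subjclass[2020]{14P10; 14B05; 51F30; 03C64}

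\begin{abstract}
We classify the semialgebraic sets of dimension at most two up to bi-Lipschitz homeomorphisms, both for the outer and for the inner distance. The sets need not be closed or bounded, and their singularities are arbitrary. The complete invariant is a finite combinatorial code. In particular, we solve the outer classification problem for surface germs, and we show that bi-Lipschitz homeomorphic surfaces are semialgebraically bi-Lipschitz homeomorphic.
\end{abstract}

\maketitle

\section{Introduction}

The inner Lipschitz geometry of germs of semialgebraic surfaces has been understood since 1999, when Birbrair \cite{B} showed that it is encoded by a weighted graph. Fernandes and Sampaio \cite{FS} proved the following global result, in which a \emph{lipeomorphism} is a bi-Lipschitz homeomorphism.

\begin{theorem}[Theorem of Fernandes and Sampaio]\label{thm:FS}
Two closed semialgebraic surfaces with isolated inner Lipschitz singularities are inner lipeomorphic exactly when they have equivalent inner Lipschitz codes.
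\end{theorem}

Their code consists of the topological type of the surface and of rational numbers attached to its singular points and its ends.

Our aim is to remove all the hypotheses on the surfaces and to pass from the inner distance to the outer, that is, Euclidean, distance. The outer problem contains the inner one, by the normal embedding construction of Birbrair and Mostowski \cite{BM}. It is stated as open, already for germs, in the survey \cite{BGs}, and to our knowledge it has remained so. The known cases include real curves \cite{BF} and complex curves (see \cite{NP}). They also include a H\"older triangle together with the graph of a Lipschitz function, classified by the pizzas of \cite{BFGG}, and normal pairs of H\"older triangles, classified by Birbrair and Gabrielov \cite{BG}. Snakes and circular snakes were studied in \cite{GS,CMS} as further steps towards the general case. We prove the following.

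\begin{theorem}\label{thm:main}
Let $X\subset\R^n$ and $Y\subset\R^m$ be semialgebraic sets of dimension at most two. The following statements are equivalent:
\begin{itemize}
\item[(1)] $X$ and $Y$ are outer lipeomorphic;
\item[(2)] $X$ and $Y$ are semialgebraically outer lipeomorphic;
\item[(3)] the outer Lipschitz codes of $X$ and $Y$ are equivalent.
\end{itemize}
\end{theorem}

The code of a germ is a finite graph with a piecewise affine function on its square, together with some data for the circles of the link (Definition \ref{def:local}). It is a complete invariant of the germ (Theorem \ref{thm:local}). The code of a set is assembled from finitely many codes of germs (Definition \ref{def:global}). In high dimensions, (1) does not imply (2); see \cite{KLPS}.

As a consequence we obtain the inner classification of all connected semialgebraic sets of dimension at most two (Corollary \ref{cor:inner}). For closed sets it takes an explicit form, which extends Theorem \ref{thm:FS} to arbitrary singularities (Corollary \ref{cor:explicit}). We do not determine which abstract codes occur, and we do not treat ambient equivalence.

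Several ideas come from earlier work. We use Valette's non-archimedean link \cite{V1}. Our heights and zones are intrinsic versions of the depths and zones of \cite{BG,GS}. The idea of recording the valuative balls on which a set fails to be trivial appears, for a finer equivalence relation, in the work of Bradley-Williams and Halupczok \cite{BWH}. The main new step is a normal form for the whole link (Proposition \ref{prop:normal}).

\section{Preliminaries}

\begin{definition}
An {\bf outer lipeomorphism}, or simply a {\bf lipeomorphism}, is a bijection which is bi-Lipschitz for the Euclidean distances. The {\bf inner distance} between two points of a connected semialgebraic set is the infimum of the lengths of the paths joining them in the set; it defines the {\bf inner lipeomorphisms}. A set is {\bf Lipschitz normally embedded (LNE)} if the two distances on it are equivalent.
\end{definition}

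\subsection{The link of a germ}

Let $K$ be the real closed field of germs at $0^+$ of semialgebraic functions of $t$, with its valuation $\ord\colon K\to\Q\cup\{\infty\}$, where $\ord t=1$. We put $t^\infty=0$. We write $a\lesssim b$, $a\asymp b$ and $a\ll b$ for $\ord a\ge\ord b$, $\ord a=\ord b$ and $\ord a>\ord b$. Lipschitz constants are always real numbers. We use three facts about $K$.

\begin{itemize}
\item[(F1)] A semialgebraic subset of $K$ contains all sufficiently large positive infinitesimals if and only if it contains all sufficiently small positive reals, because it is a finite union of points and intervals. Consequently, a semialgebraic estimate $f\lesssim g$ valid at each point of a semialgebraic set holds there with a single real constant.
\item[(F2)] (Preparation \cite{DS}.) Given a semialgebraic function $f$ on an interval of $K$, the interval can be cut at finitely many points so that, on each open subinterval, $f(u)\asymp c|u-u_0|^\kappa$. Here $c,u_0\in K$, $\kappa\in\Q$, and $u_0$ is outside the subinterval.
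\item[(F3)] The theory of real closed fields with a proper convex valuation ring is model complete \cite{CD}. Every subset of $\Q^k$ definable in the valued field $K$ is semilinear \cite{vdD}.
\end{itemize}

\begin{definition}
A {\bf marked germ} is the germ at $0$ of a closed semialgebraic set $X\subset\R^n$ of dimension at most two, with finitely many labelled semialgebraic arcs in it, possibly none. Maps of marked germs must respect these arcs and their labels. The {\bf link} of $X$ is
$$V=\{x\in X(K)\ \colon\ |x|=t\},$$
the set of arcs of $X$ parametrized by the norm. The marked arcs are the {\bf marked points} of $V$. For $x,y\in V$ we put $\tord(x,y)=\ord|x-y|\ge1$.
\end{definition}

The next lemma is a variant of a known criterion; see \cite[Proposition 2.6]{BG}.

\begin{lemma}\label{lem:arcs}
A semialgebraic bijection between the links of $X$ and $Y$ which preserves $\tord$ is induced by a norm-preserving semialgebraic lipeomorphism of germs.
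\end{lemma}

\begin{proof}
The bijection is a semialgebraic family of bijections between the sections of $X$ and $Y$ by the spheres of radius $t$. They are uniformly bi-Lipschitz by (F1). Let $F\colon X\to Y$ be the resulting map.

If $F$ is not Lipschitz, then $|F(x)-F(y)|/|x-y|$ is unbounded along a pair of semialgebraic curves $x(s),y(s)$ tending to $0$. Neither curve is constant, since $F$ preserves the norm. Let $z(s)$ be the point of the first curve with norm $|y(s)|$. The speed of a semialgebraic arc parametrized by the norm tends to $1$. So $|x-z|$ and $|F(x)-F(z)|$ are at most $2|x-y|$, and $|F(z)-F(y)|\le C|z-y|\le3C|x-y|$. This is a contradiction. The same argument applies to $F^{-1}$.
\end{proof}

We also need Valette's Lipschitz conic structure \cite[Theorem 3.4.1 and Remark 3.4.2]{V2}. A marked germ is homeomorphic to a cone, by a map which preserves the norm and sends the marked arcs to generators, in such a way that the contractions $r_s$ of the cone by factors $s\in[0,1]$ have two properties on $X$: the map $(s,x)\mapsto r_s(x)$ is Lipschitz, and $r_s$ is bi-Lipschitz for each $s>0$.

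Since $r_sr_{s'}=r_{ss'}$, the bi-Lipschitz constants are uniform for $s$ bounded away from $0$. Let $\pi_t(x)$ be the point of norm $t$ on the generator through $x$. It follows that, for $|x|,|y|\in[t/C,Ct]$ and $t$ small,
\begin{equation}\label{eq:cone}
|x-y|\quad\text{is comparable to}\quad|\pi_t(x)-\pi_t(y)|+\big||x|-|y|\big|,
\end{equation}
with constants depending only on $X$ and $C$.

\subsection{Lipeomorphisms between intervals}

The following lemma synchronizes the parametrizations of two nearby curves.

\begin{lemma}\label{lem:sync}
Let $J=[a,b]\subset K$ with $0\le a<b$, and let $x,y\colon J\to K^n$ be semialgebraic bi-Lipschitz embeddings. Let $q(s)=t^\alpha s^\kappa$ with $\alpha,\kappa\in\Q$, and $\kappa>0$ if $a=0$. Assume that $|y(s)-x(s)|\lesssim q(s)$ for $s=a,b$, and that for each $s\in J$ there is $w\asymp s$ in $J$ with $|y(s)-x(w)|\lesssim q(s)$. Then there is an increasing semialgebraic lipeomorphism $\varphi\colon J\to J$ such that $|y(\varphi(s))-x(s)|\lesssim q(s)$ for all $s$.
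\end{lemma}

\begin{proof}
By (F1), for a large real $C$ the closed bounded set
$$R=\{(s,w)\in J^2\ \colon\ s/C\le w\le Cs,\ |y(s)-x(w)|\le Cq(w)\}$$
contains $(a,a)$ and $(b,b)$, and its first projection is $J$. Define a nondecreasing function by
$$\chi(w)=\min\{s\ \colon\ (s,w')\in R\text{ for some }w'\ge w\}.$$
Let $s=\chi(w)$, with $(s,w')\in R$ and $w'\ge w$. There is also $w''\le w$ with $(s,w'')\in R$. If $s=a$, take $w''=a$. Otherwise, the points below $s$ are related only to points below $w$, and $R$ is closed. Now $w'\asymp w''\asymp s$ and $w'-w''\asymp|x(w')-x(w'')|\lesssim q(s)$. Hence
$$\chi(w)\asymp w\qquad\text{and}\qquad|y(\chi(w))-x(w)|\lesssim q(w).$$
We have $\chi(a)=a$. We redefine $\chi(b)=b$, which keeps all these properties.

Let $w<w'$ and $m=\min\{q(w),q(w')\}$. There is a real $M\ge1$, independent of $w,w'$, such that
$$(w'-w)/M-Mm\le\chi(w')-\chi(w)\le M(w'-w)+Mm.$$
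Indeed, if $w\asymp w'$, this follows from the last estimate because $x$ and $y$ are bi-Lipschitz. If $w\ll w'$, both differences are $\asymp w'$. The constant is uniform by (F1).

Put $\tilde q=Mq$ on $(a,b)$ and $\tilde q(a)=\tilde q(b)=0$. Put $\Lambda(z)=Mz$ for $z\ge0$ and $\Lambda(z)=z/M$ for $z\le0$. Then $\chi(s)-\chi(w)\le\Lambda(s-w)+\tilde q(s)+\tilde q(w)$ for all $s,w\in J$. As in McShane's extension formula, set
$$\varphi(s)=\inf_{w\in J}\big(\chi(w)+\tilde q(w)+\Lambda(s-w)\big).$$
All difference quotients of $\varphi$ lie in $[1/M,M]$, and $|\varphi-\chi|\le\tilde q$. So $\varphi$ fixes $a$ and $b$ and has the required property.
\end{proof}

\section{Links of semialgebraic surfaces}\label{sec:links}

Fix a marked germ $X$ with link $V$. A {\bf segment} is a subset of $V$ semialgebraically homeomorphic to $[0,1]\subset K$. Connectedness of subsets of $V$ will mean connectedness by segments. The {\bf length} of a segment is the sum of the total variations of its coordinates. It is $\asymp$ the diameter, because each coordinate is monotone on finitely many pieces. A segment is {\bf LNE} if its parametrization by length is bi-Lipschitz.

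The link is a finite union of points and of {\bf monotone} segments, on which all the coordinates are monotone, meeting only at their ends. Monotone segments are LNE.

\subsection{Regular balls}

For rational $\beta\ge1$, the {\bf ball} of centre $x$ and radius $\beta$ is $D(x,\beta)=\{y\in V\colon\tord(x,y)>\beta\}$. Its connected components are its {\bf sheets}. They are finite in number, since a monotone segment meets a ball in a connected set.

\begin{definition}
A ball $D$ is {\bf regular} if:
\begin{itemize}
\item[(R1)] it contains no marked point, no point at which $V$ fails to be a $1$-manifold without boundary, and no simple closed curve;
\item[(R2)] every segment contained in $D$ is LNE;
\item[(R3)] if $x,y$ lie in the same sheet and $z\in D$, then the sheet of $z$ contains a point $z'$ with $\tord(y,z')\ge\tord(x,z)$.
\end{itemize}
\end{definition}

Let $D$ be regular of radius $\beta$. By (R1), each sheet $A$ lies in a segment whose ends are outside $D$. Thus $A=\{x(u)\colon u\ll t^\beta\}$, where $x(u)$ parametrizes this segment by length and $x(0)\in A$.

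By (R2), each point of $A$ has a nearest point on any other sheet $A'$. By (R3), the order of the distance between them depends only on $A$ and $A'$. We call it the {\bf contact} $q(A,A')>\beta$. Contacts are symmetric and satisfy $q(A,A'')\ge\min\{q(A,A'),q(A',A'')\}$.

\begin{lemma}\label{lem:S}
There is a finite set $S\subset V$ such that every ball disjoint from $S$ is regular.
\end{lemma}

\begin{proof}
Let $I_i$ be the monotone segments, parametrized by length by $x_i$. Apply (F2) to all the functions $\dist(x_i(u),I_j)$. Let $S$ consist of the subdivision points so obtained, the ends of the $I_i$, and the isolated and marked points.

If $D\cap S=\emptyset$, the sheets of $D$ are the nonempty sets $I_i\cap D$, so (R1) and (R2) hold. If $D$ has radius $\beta$, the parameters of the points of $I_i\cap D$ differ by $\ll t^\beta$, and they are at distance $\gtrsim t^\beta$ from the ends of their subinterval. Hence $\dist(\cdot,I_j)$ has constant order on $I_i\cap D$. This gives (R3).
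\end{proof}

A ball contained in a regular ball $D$ is regular, because by (R2) its sheets are its nonempty intersections with those of $D$. Also, $D(x,\beta)$ is regular if $D(x,\beta')$ is regular for all $\beta'>\beta$, because any finitely many points and segments of the first ball lie in one of the others. Finally, regularity is a first-order condition, since the segments of $V$ form a semialgebraic family. By (F3), there is therefore $\rho(x)\in\Q_{\ge1}\cup\{\infty\}$ such that
$$D(x,\beta)\text{ is regular if and only if }\beta\ge\rho(x).$$
We call $\rho(x)$ the {\bf height} of $x$. If it is infinite, $x$ is {\bf singular}. Otherwise, $D(x,\rho(x))$ is the {\bf maximal ball} of $x$, and $\rho$ is constant on it.

A ball which is not regular is centred at a point of $S$, so
\begin{equation}\label{eq:rho}
\rho(x)=\max_{c\in S}\min\{\tord(x,c),\rho(c)\}.
\end{equation}
In particular, the singular points belong to $S$. We shall often use two consequences.
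\begin{itemize}
\item[(H1)] If $\tord(x,y)>\min\{\rho(x),\rho(y)\}$, then $x$ and $y$ have the same maximal ball.
\item[(H2)] If $\rho\ge\beta$ on a connected set, then any two of its points are at distance $\lesssim t^\beta$. Indeed, a segment joining them stays within a real multiple of $t^\beta$ from the finite set $S$.
\end{itemize}

\subsection{Zones}

\begin{definition}
A {\bf zone} of height $\beta$ is a connected component of $\{\rho=\beta\}$. The set of all zones is denoted by $\Gamma$.
\end{definition}

Let us show that $\Gamma$ is a finite graph. On a monotone segment $x(u)$, let $x(u_c)$ be a point nearest to $c\in S$. Then
$$\tord(x(u),c)=\min\{\ord(u-u_c),\tord(x(u_c),c)\}.$$
Cut the segment at the $u_c$ and at the midpoints between consecutive ones. By \eqref{eq:rho}, on each part we have $\rho(x(u))=\min\{\ord(u-u_0),\rho(x(u_0))\}$, where $u_0$ is an end of that part. Thus $\rho$ is monotone on each part and takes all the rational values between its values at the ends.

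Choose $1=\beta_0<\dots<\beta_k<\beta_{k+1}=\infty$ including all these end values. The zones of heights $\beta_j$ are finite in number; we call them {\bf nodes}. The components of $\{\beta_j<\rho<\beta_{j+1}\}$ are finite in number; we call them {\bf edges}. Such an edge $e$ contains exactly one zone $e(\beta)$ for each rational $\beta\in(\beta_j,\beta_{j+1})$, and it joins a node of height $\beta_j$ to a node of height $\beta_{j+1}$. Adding values $\beta_j$ only subdivides this graph.

A zone of finite height is either {\bf closed}, that is, a circle forming a component of $V$, or {\bf open}. Closed zones are isolated nodes. An open node is adjacent to exactly two edges.

Fix a finite $\beta$, and let $\mathcal B_\beta$ be the set of maximal balls of radius $\beta$. They lie in finitely many disjoint sets $\{\tord(\cdot,c)\ge\beta\}$ with $c\in S$. On each of these, $x\mapsto\lim_{t\to0}(x-c)/t^\beta$ identifies the balls with points of $\R^n$. This defines a topology on $\mathcal B_\beta$.

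\begin{lemma}\label{lem:cover}
Let $D\in\mathcal B_\beta$ have sheets $A_1,\dots,A_m$. There are disjoint LNE segments $I_i\subset\{\rho=\beta\}$, with $I_i\cap D=A_i$, such that:
\begin{itemize}
\item[a)] each $I_i$ projects onto an arc of $\mathcal B_\beta$ which is a neighbourhood of $D$, and $D$ is not an end of this arc;
\item[b)] the sheets of each $D'\in\mathcal B_\beta$ close to $D$ are the sets $I_i\cap D'$, and their contacts are the $q(A_i,A_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\lambda=t^\beta$ and $q_{ij}=q(A_i,A_j)$. Let $x_i$ parametrize by length a segment containing $A_i$, with $x_i(0)=a_i\in A_i$. Put $I_i(\epsilon)=x_i([-\epsilon\lambda,\epsilon\lambda])$. For every positive infinitesimal $\epsilon$ with $\epsilon^3\lambda\ge\max|a_i-a_j|$, conditions (R2) and (R3) give:
\begin{itemize}
\item $|x_i(u)-x_i(u')|\ge\epsilon|u-u'|$ for $|u|,|u'|\le\epsilon\lambda$;
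\item for $i\ne j$, the function $\dist(\cdot,I_j(\epsilon))$ is at least $\epsilon t^{q_{ij}}$ on $I_i(\epsilon)$ and at most $t^{q_{ij}}/\epsilon$ on $I_i(\epsilon^2)$;
\item every $y\in V$ with $|y-a_1|\le\epsilon^3\lambda$ lies in some $I_i(\epsilon^2)$.
\end{itemize}
By (F1), these statements hold for all small real $\epsilon>0$. Take $I_i=I_i(\epsilon)$. The points $c\in S$ with $\rho(c)>\beta$ are outside $D$, so \eqref{eq:rho} gives $\rho=\beta$ on $I_i$ if $\epsilon$ is small.

By the first statement, $I_i$ is LNE, projects onto an arc, and meets each ball in a connected set. By the other two, the $I_i$ are disjoint, they cover every ball close to $D$, and each of them meets such a ball, with the stated contacts.
\end{proof}

Thus $\mathcal B_\beta$ is a $1$-manifold. The sheets form a finite covering space of it, along which contacts are locally constant. By (H2), a segment in $\{\rho=\beta\}$ has length $\lesssim t^\beta$, so it defines a path in this covering space. Hence the components of the covering space are the zones of height $\beta$.

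The component of $\mathcal B_\beta$ under a zone is its {\bf base}. The base of an open zone is an open arc, and the zone has exactly one sheet over each point of it. The base of a closed zone is a circle, which may be covered several times. Zones with the same base are {\bf parallel}. Oriented parallel zones are {\bf co-oriented} if they induce the same orientation on the base.

For zones $Z,Z'$ put
$$\tau(Z,Z')=\max\{\tord(x,y)\ \colon\ x\in Z,\ y\in Z'\}.$$
If $Z$ and $Z'$ are not parallel, then (H1) and (H2) show that $\tord(x,y)=\tau(Z,Z')$ for all $x\in Z$ and $y\in Z'$, and that this number is at most the smaller height. If they are distinct and parallel, then $\tau(Z,Z')$ exceeds their height. It is the largest contact between their sheets in any given ball of the base. By (F3), $\tau(e(\beta),e'(\beta'))$ is a piecewise affine function of $(\beta,\beta')$ for any edges $e,e'$.

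\subsection{The code of a germ}

\begin{definition}[Outer Lipschitz code of a germ]\label{def:local}
The {\bf code} of the marked germ $X$ consists of:
\begin{itemize}
\item[i)] the graph $\Gamma$, with its heights and the labels of the marked points;
\item[ii)] the function $\tau$;
\item[iii)] for each closed zone $Z$, the list $\mu(Z)$, with repetitions, of the contacts between one sheet of $Z$ and the other sheets of $Z$ in the same ball;
\item[iv)] the relation of co-orientation between oriented closed zones.
\end{itemize}
An {\bf isomorphism} of codes is a bijection $\theta$ between the sets of zones, together with a matching of the orientations of $Z$ and $\theta(Z)$ for each closed zone $Z$, which preserves i)--iv). Here the graphs are formed with the same values $\beta_j$.
\end{definition}

The code is given by finitely many rational numbers and finite combinatorial data, and there are only finitely many bijections to test between two codes.

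\begin{example}
\begin{itemize}
\item[a)] The horn $\{x^2+y^2=z^{2\beta},\ z\ge0\}$ has a single zone. It is closed, of height $\beta$, with empty list $\mu$.
\item[b)] The complex cusp $z^2=w^3$ has a single zone. It is closed, of height $1$, with $\mu=(3/2)$.
\item[c)] For $\{(x,y,z)\in\R^3\colon y^2=x^3\}$, the graph is a circle with two singular points and two nodes of height $1$. The two edges $e,e'$ at either singular point satisfy $\tau(e(\beta),e'(\beta))=3\beta/2$.
\end{itemize}
\end{example}

The edges of $\Gamma$ adjacent to a marked point correspond to the local components of the complement of the marked arc in $X$, along that arc. We call these the {\bf wings} of the arc. The components of the germ of $X$ with $0$ and the marked arcs removed are the {\bf sectors}.

An isomorphism of codes gives bijections of marked arcs, of wings and of sectors, and it matches the orientations of those sectors which correspond to circles of $V$. So does a lipeomorphism of marked germs. We call the two {\bf compatible} if these correspondences agree.

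\section{Classification of germs}

\begin{theorem}\label{thm:local}
Let $X$ and $Y$ be marked germs.
\begin{itemize}
\item[(a)] Every isomorphism of their codes is compatible with a norm-preserving semialgebraic lipeomorphism $X\to Y$.
\item[(b)] Every lipeomorphism $X\to Y$, semialgebraic or not, is compatible with an isomorphism of their codes.
\end{itemize}
\end{theorem}

\subsection{A normal form}

Add values $\beta_j$ so that the following holds over each interval $(\beta_j,\beta_{j+1})$. For distinct edges, the functions $\tau_{ee'}(\beta)=\tau(e(\beta),e'(\beta))$ are affine, and any two of them, or any of them and the function $\beta$, are identical or nowhere equal. We extend these functions to the finite ends of the interval by continuity. Two edges over the same interval are {\bf parallel} if their zones of equal height are parallel.

In the base of each class of parallel nodes of finite height, choose two balls, called {\bf cut balls}. In each cut ball choose a {\bf cut point} $a_A$ on every sheet $A$, so that $\tord(a_A,a_{A'})=q(A,A')$. This is done one sheet at a time: take for $a_A$ a point of $A$ nearest to $a_{A'}$, where $A'$ has the largest contact with $A$ among the previous sheets.

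A cut point divides its sheet into two halves. By Lemma \ref{lem:cover}, these point to the two sides of the ball in the base.

\begin{lemma}\label{lem:cut}
Let $A\ne A'$ be sheets of a cut ball, with cut points $a,a'$ and contact $q$. Each $x\in A$ is at distance $\asymp t^q$ from the half of $A'$ on the same side. If $y\in A'$ is on the opposite side, then
$$|x-y|\asymp|x-a|+|a-a'|+|a'-y|.$$
\end{lemma}

\begin{proof}
Let $I\supset A$ and $I'\supset A'$ be given by Lemma \ref{lem:cover}. Split $I'$ at $a'$ into $I'_+$ and $I'_-$, with $I'_+$ on the side of $x$. Let $[a,x_1]\subset I$ be a segment through $x$ ending in a nearby ball, different from the cut ball. For a large real $C$, the whole of $[a,x_1]$ is within $Ct^q$ of $I'$, and $|a-a'|\le Ct^q$.

Let $x_0$ be the last point of $[a,x_1]$ within $Ct^q$ of $I'_-$. Then $x_0\ne x_1$, so all of $[x_0,x_1]$ is within $Ct^q$ of $I'_+$. Since $I'$ is LNE, $|x_0-a'|\lesssim t^q$. Since $I$ is LNE, all of $[a,x_0]$ is at distance $\lesssim t^q$ from $a'$. This proves the first assertion.

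Now take $x'\in A'$ on the side of $x$ with $|x-x'|\asymp t^q$. As $|x-y|\gtrsim t^q$, we get
$$|x-y|\asymp|x'-y|+t^q\asymp|x'-a'|+|a'-y|+t^q,$$
and the second assertion follows.
\end{proof}

The cut points and the singular points divide $V$, apart from its isolated points, into segments of two kinds, which we call {\bf pieces}.

\begin{itemize}
\item A {\bf vertical} piece $I_e$ consists of an edge $e$ over $(\beta_j,\beta_{j+1})$ and, at each end, either a singular point or the part of a node beyond a cut point. This part lies over one of the two disjoint closed half-lines of the base bounded by the cut balls. The parameter interval of $I_e$ is $J=[t^{\beta_{j+1}},t^{\beta_j}]$.
\item A {\bf horizontal} piece lies in a node of height $\beta$, over an arc of the base joining the two cut balls. Its parameter interval is $J=[t^\beta,2t^\beta]$. We fix a direction on each such arc, and parametrize the pieces over it in that direction.
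\end{itemize}

\begin{lemma}\label{lem:param}
Each piece $I$ has a semialgebraic bi-Lipschitz parametrization $x_I\colon J\to I$ with $\rho(x_I(s))=\ord s$.
\end{lemma}

\begin{proof}
The height is monotone along $I$. Let $x,y\in I$ with $\rho(x)\le\rho(y)$. If they have the same maximal ball, the segment $[x,y]\subset I$ lies in one sheet, and (R2) applies. Otherwise, by (H1) and (H2), both $|x-y|$ and the length of $[x,y]$ are $\asymp t^{\rho(x)}$. So $I$ is LNE.

A horizontal piece has length $\asymp t^\beta$. A vertical piece has length $\asymp t^{\beta_j}$, and on it $\rho=\min\{\ord u,\beta_{j+1}\}$, where $u$ is the length measured from the end of height $\beta_{j+1}$. In both cases we take $s$ affine in the length.
\end{proof}

\begin{lemma}\label{lem:ends}
Let $e\ne e'$ be edges adjacent to nodes $Z,Z'$ of the same finite height $\beta$. Then $I_e\cap Z$ and $I_{e'}\cap Z'$ lie over the same half-line if and only if $e,e'$ are parallel and $\tau_{ee'}(\beta)>\beta$. In this case $\tau(Z,Z')=\tau_{ee'}(\beta)$.
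\end{lemma}

\begin{proof}
Put $s_\epsilon=\epsilon t^\beta$ if $\beta$ is the smaller end height of $e$, and $s_\epsilon=t^\beta/\epsilon$ otherwise. Let $f(s)=\dist(x_{I_e}(s),I_{e'})$.

Suppose that $e,e'$ are parallel, and write $\tau_{ee'}(\gamma)=\alpha+\kappa\gamma$. Then $f(s)\asymp t^\alpha s^\kappa$ when $\ord s$ is in the open interval of heights. So
$$\epsilon\le f(s_\epsilon)/(t^\alpha s_\epsilon^\kappa)\le1/\epsilon$$
for large infinitesimals $\epsilon$, and hence for small reals $\epsilon$. For the latter, $x_{I_e}(s_\epsilon)\in Z$ and $\ord f(s_\epsilon)=\tau_{ee'}(\beta)$. If this number exceeds $\beta$, then $I_{e'}$ meets the maximal ball of $x_{I_e}(s_\epsilon)$. So the half-lines coincide, and the contact is $\tau_{ee'}(\beta)$.

Conversely, suppose that the half-lines coincide. There is a rational $\eta>0$ such that $f(s_\epsilon)\le t^{\beta+\eta}$ for small reals $\epsilon$, and hence for large infinitesimals. So $I_{e'}$ meets a maximal ball of $e(\gamma)$ for all $\gamma$ near $\beta$, with contact at least $\beta+\eta$. Thus $e'$ is parallel to $e$ and $\tau_{ee'}(\beta)>\beta$.
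\end{proof}

Two pieces are {\bf companions} if they come from parallel edges, or if they are horizontal and lie over the same arc. This is an equivalence relation. For distinct vertical companions with $\tau_{ee'}(\beta)=\alpha+\kappa\beta$, put $q_{II'}(s)=t^\alpha s^\kappa$. For distinct horizontal companions with contact $q$, put $q_{II'}(s)=t^q$. Put $q_{II}=0$. In all cases $q_{II'}(s)\lesssim s$.

\begin{proposition}[Normal form]\label{prop:normal}
The parametrizations of Lemma \ref{lem:param} can be chosen so that, for all companions $I,I'$ and all $s,s'\in J$,
\begin{equation}\label{eq:normal}
|x_I(s)-x_{I'}(s')|\asymp|s-s'|+q_{II'}(s).
\end{equation}
\end{proposition}

\begin{proof}
Let $I\ne I'$ be companions, with any parametrizations as in Lemma \ref{lem:param}, and put $q=q_{II'}$. We claim that
\begin{equation}\label{eq:dist}
\dist(x_I(s),I')\asymp q(s),
\end{equation}
and that the hypotheses of Lemma \ref{lem:sync} hold.

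Suppose first that $q(s)\ll s$. Then $I'$ meets the maximal ball of $x_I(s)$ in a sheet whose contact with that of $x_I(s)$ is $\ord q(s)$. At the end heights of vertical pieces this is Lemma \ref{lem:ends}. In a cut ball, $I$ and $I'$ contain only half-sheets, but these are on the same side and Lemma \ref{lem:cut} applies. So \eqref{eq:dist} holds, and the nearest point has the same height, that is, a parameter $\asymp s$. If $s$ is an end of $J$, then $x_I(s)$ and $x_{I'}(s)$ are cut points of one ball, at distance $\asymp q(s)$.

Suppose next that $q(s)\asymp s$. Then the pieces are vertical and $\ord s$ is an end height. By (H2), their ends $b,b'$ of height $\beta_{j+1}$ satisfy $\tord(b,b')\ge\beta$ for all $\beta<\beta_{j+1}$. Hence $|x_I(s)-x_{I'}(s)|\lesssim s$. If $s\ne0$, then Lemma \ref{lem:ends} shows that $I'$ misses the maximal ball of $x_I(s)$, so $\dist(x_I(s),I')\gtrsim s$. The claim is proved.

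Now treat the pieces of a class of companions one at a time. Given a new piece $I'$, choose a previous piece $I$ such that $q_{II'}\lesssim q_{I''I'}$ on $J$ for all previous $I''$. This is possible because the affine functions do not cross. Reparametrize $I'$ by Lemma \ref{lem:sync}, so that $|x_I(s)-x_{I'}(s)|\lesssim q_{II'}(s)$. The relation $\rho(x_{I'}(s))=\ord s$ is kept. By induction and the inequality for contacts,
$$|x_{I''}(s)-x_{I'}(s)|\lesssim q_{I''I}(s)+q_{II'}(s)\lesssim q_{I''I'}(s).$$
In the end, $|x_I(s)-x_{I'}(s)|\lesssim q_{II'}(s)$ for all companions. This gives the upper bound in \eqref{eq:normal}. By \eqref{eq:dist}, the left side of \eqref{eq:normal} is $\gtrsim q_{II'}(s)$. It is then also $\gtrsim|x_{I'}(s)-x_{I'}(s')|\asymp|s-s'|$.
\end{proof}

\subsection{Completeness of the code}

\begin{proof}[Proof of Theorem \ref{thm:local}(a)]
Let $\theta$ be an isomorphism, and use the same values $\beta_j$ for $X$ and $Y$. We first define a bijection $I\mapsto\theta I$ of pieces which respects common ends, directions, companions and the functions $q_{II'}$.

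Vertical pieces, and the horizontal pieces of open nodes, correspond through $\theta$. By Lemma \ref{lem:ends}, the code determines which edges lie over the same end of a base. So we can direct the bases of open nodes in $X$ and $Y$ in corresponding ways.

Consider next a class of parallel closed zones. Orient its base, and give the base in $Y$ the matching orientation, which is well defined by iv). Let $\mathcal F$ be the set of sheets of the first cut ball, and let $\sigma$ be the monodromy. It preserves contacts, and its orbits are the zones. Define $\mathcal F'$ and $\sigma'$ in the same way for $Y$. We need a bijection $\mathcal F\to\mathcal F'$ which induces $\theta$ on orbits, preserves contacts and carries $\sigma$ to $\sigma'$. We build it one orbit at a time.

Given a new orbit $Z$, choose a previous orbit $Z_1$ for which $q_1=\tau(Z,Z_1)$ is largest. Choose $A\in Z$ and $A_1\in Z_1$ with contact $q_1$. Choose $A'\in\theta(Z)$ having contact $q_1$ with the image of $A_1$; this is possible because $\sigma'$ is transitive on $\theta(Z_1)$. For the first orbit, $A$ and $A'$ are arbitrary. Send $\sigma^iA$ to $\sigma'^iA'$.

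The list $\mu(Z)$ determines the size $d$ of the orbit. For each $q$, the set $\{i\colon q(A,\sigma^iA)\ge q\}$, with $i=0$ included, is a subgroup of $\Z/d\Z$ whose order is determined by $\mu(Z)$. So the map is well defined and preserves contacts within $Z$. For a sheet $A_2\ne A_1$ of a previous orbit, the choice of $q_1$ gives $q(A,A_2)=\min\{q_1,q(A_1,A_2)\}$, and likewise in $Y$. By equivariance, all contacts are preserved. Following each sheet around the base, we obtain the bijection of horizontal pieces.

Put both links in normal form. Define $h(x_I(s))=x_{\theta I}(s)$, and $h=\theta$ on isolated points. This is a semialgebraic bijection which maps each zone $Z$ onto $\theta(Z)$. We show that $|h(x)-h(y)|\lesssim|x-y|$ for $x\ne y$.

If the zones of $x$ and $y$ are not parallel, both orders are given by $\tau$. If they are parallel of height $\beta$ but the maximal balls differ, then $|x-y|\asymp t^\beta\gtrsim|h(x)-h(y)|$.

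Finally, let $x$ and $y$ have the same maximal ball. By Lemma \ref{lem:ends} they lie on companions, and \eqref{eq:normal} applies, unless they lie on opposite sides in a cut ball. In that case, let $a,a'$ be the cut points of their sheets. By Lemma \ref{lem:cut}, or by (R2) if $a=a'$, we have $|x-y|\asymp|x-a|+|a-a'|+|a'-y|$. By \eqref{eq:normal}, $h$ preserves the order of each of these three terms, and the triangle inequality gives the estimate.

By symmetry, $h$ preserves $\tord$. We conclude by Lemma \ref{lem:arcs}.
\end{proof}

\subsection{Invariance of the code}

\begin{proof}[Proof of Theorem \ref{thm:local}(b)]
A lipeomorphism $f$ need not preserve semialgebraic arcs, so we pass to a nonprincipal ultrapower $\mathbf R$ of $\R$. Let $v$ be the valuation whose ring consists of the finite elements. Evaluation at a fixed positive infinitesimal, again denoted by $t$, embeds $K$ in $\mathbf R$. By (F3), this is an elementary embedding of valued fields.

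So the link $\mathbf V$ over $\mathbf R$ has the same nodes, edges and normal form as $V$. The only change is that heights along an edge run through an interval of the value group of $\mathbf R$. The zones of rational or infinite height are the extensions of the zones of $V$, with the same $\tau$ and $\mu$.

Let $T=\{s>0\colon v(s)=1\}$ and $\Omega_X=\{x\in X(\mathbf R)\colon|x|\in T\}$. By \eqref{eq:cone}, the map $x\mapsto(\pi_t(x),|x|)$ identifies $\Omega_X$ with $\mathbf V\times T$. It preserves valuations of distances, marked arcs and internal paths. Since $|f(x)|$ is comparable to $|x|$, the extension of $f$ is a bijection $\Omega_X\to\Omega_Y$ preserving the same things.

A ball of radius $\beta\ge1$ in $\Omega_X$ is a product $D\times T'$, where $D$ is a ball of $\mathbf V$ and $T'$ is convex. Consider the following conditions on a ball of $\mathbf V$ or of $\Omega_X$, with sheets defined by internal paths:
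\begin{itemize}
\item all its points are unmarked manifold points, of dimension $1$ or $2$ respectively, and each internal loop in it is internally contractible in it;
\item any two points of a sheet are joined in that sheet by an internal path whose diameter is $\lesssim$ their distance;
\item condition (R3).
\end{itemize}
An internal path in the graph $\mathbf V$ contains a segment with the same ends. So these conditions hold for $D$ exactly when $D$ is regular. They hold for $D\times T'$ exactly when they hold for $D$, and they are preserved by $f$. Hence $f$ preserves the function $\rho\circ\pi_t$.

The components of the level sets of this function are the sets $Z\times T$, where $Z$ is a zone. So $f$ induces a bijection $\theta$ of zones which preserves heights, labels and $\tau$. It maps edges to edges. It also preserves adjacency, since an edge is adjacent to a node exactly when both lie in one component of $\{\beta_j\le\rho<\beta_{j+1}\}$ or of $\{\beta_j<\rho\le\beta_{j+1}\}$. Moreover, $f$ preserves maximal balls, their sheets and the contacts of these, so $\theta$ preserves $\mu$.

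For a closed zone $Z$, the action of $f$ on winding numbers of internal loops in $Z\times T$ matches the orientations of $Z$ and $\theta(Z)$. To see that co-orientation is preserved, we use the following criterion. Oriented parallel closed zones $Z,Z'$ of height $\beta$ are co-oriented if and only if there are internal loops $\ell$ in $Z\times T$ and $\ell'$ in $Z'\times T$, with positive winding numbers, such that $v(\ell(u)-\ell'(u))>\beta$ for all $u$.

To prove it, note that the parameter $s$ of the normal form defines a map $\varpi$ from $Z\cup Z'$ to a circle of length $2t^\beta$, made of two copies of $J$. It is a covering on each zone, and it is Lipschitz by \eqref{eq:normal} and Lemma \ref{lem:cut}. If the zones are co-oriented, lifts of one and the same loop provide $\ell$ and $\ell'$. Conversely, given $\ell$ and $\ell'$, the loops $\varpi\pi_t\ell$ and $\varpi\pi_t\ell'$ are pointwise at distance $\ll t^\beta$. So they have the same degree, and the orientations agree.

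The criterion is preserved by $f$. Thus $\theta$ is an isomorphism of codes, and by construction it is compatible with $f$.
\end{proof}

\section{Classification of semialgebraic surfaces}

Let $X\subset\R^n$ be any semialgebraic set of dimension at most two. Identify $\R^n$ with $\mathbb S^n\setminus\{\infty\}$ by stereographic projection. Let $\widehat X$ be the closure of $X\cup\{\infty\}$, and put $N=\widehat X\setminus X$, which has dimension at most one.

With $\langle x\rangle=\sqrt{1+|x|^2}$, the distance in $\mathbb S^n$ from $x$ to $y$ is $2|x-y|/(\langle x\rangle\langle y\rangle)$, and from $x$ to $\infty$ it is $2/\langle x\rangle$. Hence the lipeomorphisms $X\to Y$ correspond exactly to the lipeomorphisms $\widehat X\to\widehat Y$ which respect $\infty$ and $N$. This observation is due to \cite{GO,Sa}.

Call a point of $\widehat X\setminus\overline N$ {\bf smooth} if $\widehat X$ is lipeomorphic to the plane near it. Let $\Sigma$ be the set of all the other points of $\widehat X$. A point of $\Sigma\setminus\{\infty\}$ is {\bf ordinary} if the germ of $(\widehat X,\Sigma)$ there is lipeomorphic to that of $(L\times\R,\{0\}\times\R)$, where $L$ is a closed semialgebraic germ of dimension at most one, and $N$ is locally empty or equal to $\Sigma$.

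The set $\widehat X$ has a semialgebraic stratification, compatible with $N$, along whose strata it is locally bi-Lipschitz trivial \cite{Pa,NV}. So $\Sigma$ is a compact semialgebraic set of dimension at most one, and all but finitely many of its points are ordinary. By Theorem \ref{thm:local}, the charts at smooth and ordinary points can be taken semialgebraic.

In a chart at an ordinary point, consider the maps $(c,u)\mapsto(c,u+\omega(c,u))$, where $\omega$ is semialgebraic with small support and Lipschitz constant less than $1$. They extend by the identity to lipeomorphisms of $\widehat X$. We call their compositions {\bf slides}. Slides preserve $\Sigma$, $N$, the directions along $\Sigma$ and the wings. Their orbits in the set of ordinary points are open, so they are its components.

The {\bf vertices} of $\Sigma$ are its non-ordinary points, together with one point on each circle of ordinary points. By sliding, this last choice does not matter. The vertices divide $\Sigma$ into {\bf singular edges}.

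\begin{definition}[Outer Lipschitz code]\label{def:global}
The {\bf outer Lipschitz code} of $X$ consists of:
\begin{itemize}
\item[i)] the graph $\Sigma$, with the vertex $\infty$ and the vertices and singular edges lying in $N$ distinguished;
\item[ii)] the code of $\widehat X$ at each vertex, where the half-branches of $\Sigma$ are marked and labelled according to whether they lie in $N$;
\item[iii)] for each singular edge, the bijection between the wings at its two ends obtained by following the edge;
\item[iv)] for each component of the surface $\widehat X\setminus\Sigma$, its orientability, its genus and its set of ends, and, if it is orientable, the orientations induced on the ends, up to simultaneous reversal.
\end{itemize}
The ends in iv) are read from i)--iii). Cut the links of the vertices at their marked points, and join the resulting arcs according to iii). This gives finitely many circles, one for each end.

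Two codes are {\bf equivalent} if there are an isomorphism of the graphs i) and isomorphisms of the codes ii), agreeing on the half-branches and respecting iii), such that the induced correspondence of oriented circles, together with a bijection of the components, respects iv).
\end{definition}

Deciding equivalence is a finite check. For the proof of Theorem \ref{thm:main} we need two extension lemmas.

\begin{lemma}\label{lem:interp}
Let $k$ be the germ at the origin of a semialgebraic lipeomorphism of $L\times\R$ which preserves the axis $\{0\}\times\R$, its direction and each of its wings. Then there is a semialgebraic local lipeomorphism, defined near a short interval $[-\delta,\delta]$ of the axis and injective on it, which equals $k$ near $-\delta$ and the identity near $\delta$.
\end{lemma}

\begin{proof}
Write $k(0,u)=(0,\kappa(u))$ and put $k_0(c,u)=(c,\kappa(u))$. The map $k_0$ for $u\le0$ glues with the identity for $u\ge0$. So it suffices to pass from $k_0^{-1}k$ to the identity over some interval $[a,b]$ of small negative $u$. We may therefore assume that $k$ fixes the axis pointwise.

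On the $i$-th wing use the coordinates $z=(s,u)$, where $s=|c|$, and let $k_i$ be the expression of $k$. The distance from $z$ on wing $i$ to $z'$ on wing $j$ is comparable to $|z-z'|+s^{q_{ij}}$. Here $q_{ij}\ge1$ is the tangency order of the half-branches of $L$, and the last term is absent if $i=j$. Since $k$ is Lipschitz, $|k_i(z)-k_j(z)|\le Cs^{q_{ij}}$.

By Puiseux's theorem with parameters \cite{Paw}, we can choose $[a,b]$ so that, near it, each $k_i$ is an analytic function of $(s^{1/d},u)$ for some $d$. As $k_i$ is bi-Lipschitz, it is then $C^1$ up to $s=0$. Its derivative there is triangular with positive diagonal.

Let $\chi$ be a semialgebraic $C^1$ function with values in $[0,1]$, equal to $1$ near $a$ and to $0$ near $b$. Put
$$\tilde k_i(z)=z+\chi(u)(k_i(z)-z).$$
This map fixes the axis, and its derivative there is again triangular with positive diagonal. So it is bi-Lipschitz near $[a,b]$, and it changes $s$ by a bounded factor. Moreover $|\tilde k_i(z)-\tilde k_j(z)|\le Cs^{q_{ij}}$. By the formula for the distance, the $\tilde k_i$ together form a lipeomorphism.
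\end{proof}

\begin{lemma}\label{lem:disc}
Let $\Delta,\Delta'\subset\R^2$ be semialgebraic closed discs with LNE boundaries. Every semialgebraic lipeomorphism $\partial\Delta\to\partial\Delta'$ extends to a semialgebraic lipeomorphism $\Delta\to\Delta'$.
\end{lemma}

\begin{proof}
Divide $\partial\Delta$ into $C^1$ arcs whose tangents are very close to their chords. Let $x+w(x)$ be the orthogonal projection of $x$ to the chord of its arc. Since $\partial\Delta$ is LNE, the Lipschitz constant of $w$ is as small as we wish. Extend $w$ to $\R^2$ by McShane's formula, with constant less than $1$.

Then $\mathrm{id}+w$ is a semialgebraic lipeomorphism of $\R^2$. It maps $\Delta$ onto a polygonal disc, which is piecewise linearly homeomorphic to a square. Do the same for $\Delta'$, and extend radially between the squares.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (2) implies (1). A lipeomorphism $\widehat X\to\widehat Y$ respecting $\infty$ and $N$ preserves $\Sigma$ and the ordinary points. After a slide, it also preserves the vertices. By Theorem \ref{thm:local}(b), it induces an equivalence of codes. So (1) implies (3).

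Now assume (3). By Theorem \ref{thm:local}(a), at each vertex $p$ there is a semialgebraic lipeomorphism $g_p$ of germs compatible with the given isomorphism.

\emph{Step 1: extension along $\Sigma$.} Let $E$ be a singular edge from $p$ to $p_1$, possibly with $p=p_1$. Choose $x\in E$ near the first end and $x_1\in E$ near the second. Choose slides $\alpha$ of $\widehat X$ and $\alpha'$ of $\widehat Y$ with $\alpha(x)=x_1$ and $\alpha'(g_p(x))=g_{p_1}(x_1)$.

The map $g=\alpha'g_p\alpha^{-1}$ is defined near the part of $E$ from $p$ to $x_1$, and it equals $g_p$ near $p$. By i) and iii), the germ $g_{p_1}^{-1}g$ at $x_1$ preserves the direction of $E$ and each wing. So Lemma \ref{lem:interp} lets us pass from $g$ to $g_{p_1}$ near $x_1$.

Doing this for every $E$, we get a semialgebraic local lipeomorphism $G$ defined near $\Sigma$. It maps $\Sigma$ bijectively onto the corresponding graph of $\widehat Y$. It is therefore injective on a smaller neighbourhood.

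\emph{Step 2: topological extension.} Let $U$ be a small closed semialgebraic regular neighbourhood of $\Sigma$. The closures of $\widehat X\setminus U$ and $\widehat Y\setminus G(U)$ are compact surfaces, of the types recorded in iv). The map $G$ identifies their boundaries, respecting the components and the orientations in iv). By semialgebraic triangulation and the classification of compact surfaces, $G|_U$ extends to a semialgebraic homeomorphism $H\colon\widehat X\to\widehat Y$. It is a local lipeomorphism outside a compact set $B$ of smooth points.

\emph{Step 3: correction near $B$.} Take a semialgebraic triangulation of $\widehat X$ so fine that the triangles meeting $B$, and their images, lie in planar charts. Add vertices on their sides so that the open sides and their images are $C^1$.

Around each vertex $w$ of these triangles, take a small disc which is round in a chart. Around $H(w)$, do the same if $w\in B$, and take the image of the first disc if $w\notin B$. A semialgebraic arc starting at a point crosses each small circle around it once and transversally. Hence the discs, and the triangles with the discs removed, are closed cells with LNE boundaries. They form isomorphic cell complexes in $\widehat X$ and $\widehat Y$. The frontier of the union of the cells misses $B$, and $H$ maps its arcs onto the corresponding arcs.

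Keep $H$ on this frontier and outside the cells. On each remaining arc of the complex, choose a semialgebraic lipeomorphism with the prescribed ends. Extend over each cell by Lemma \ref{lem:disc}.

In a planar chart, a continuous map which is Lipschitz on each of finitely many closed pieces is locally Lipschitz. So the new homeomorphism is a local lipeomorphism everywhere, and by compactness it is a lipeomorphism. It is semialgebraic and respects $\infty$ and $N$. This proves (2).
\end{proof}

We now turn to the inner distance. The next lemma is the construction of \cite{KO,BM}; see \cite{CGM} for closed unbounded sets. We include the argument because we do not assume that $X$ is closed.

\begin{lemma}\label{lem:model}
Every connected semialgebraic set $X$ is semialgebraically inner lipeomorphic to an LNE set $X^\circ$, which is closed if $X$ is.
\end{lemma}

\begin{proof}
By \cite{KP}, $X$ is a finite union of LNE semialgebraic sets $X_1,\dots,X_r$. Their closures in $X$ are still LNE, so we take them closed in $X$. Let $d(x,y)$ be the infimum of the lengths of the polygonal chains from $x$ to $y$ whose consecutive vertices lie in a common $X_i$. This distance is equivalent to the inner one. It is semialgebraic, because chains with at most $r$ steps suffice.

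Put $\Phi(x)=(x,d(x,X_1),\dots,d(x,X_r))$. This map is Lipschitz for $d$. For $x\in X_i$ we have
$$d(x,y)\le|x-y|+2d(y,X_i)\le3|\Phi(x)-\Phi(y)|.$$
So we can take $X^\circ=\Phi(X)$, which is the graph of a continuous map.
\end{proof}

Inner lipeomorphisms $X\to Y$ correspond to outer lipeomorphisms $X^\circ\to Y^\circ$. Theorem \ref{thm:main} therefore gives:

\begin{corollary}\label{cor:inner}
Let $X$ and $Y$ be connected semialgebraic sets of dimension at most two. The following statements are equivalent:
\begin{itemize}
\item[(1)] $X$ and $Y$ are inner lipeomorphic;
\item[(2)] $X$ and $Y$ are semialgebraically inner lipeomorphic;
\item[(3)] the outer Lipschitz codes of $X^\circ$ and $Y^\circ$ are equivalent.
\end{itemize}
\end{corollary}

For closed sets, condition (3) can be made explicit. Let $\Sigma_0$ be the set of points where $X$ is not a topological surface without boundary. Here the {\bf sectors} at $p\in X$ are the components of the germ of $X\setminus(\Sigma_0\cup\{p\})$ at $p$. The sectors at infinity are the components of $X\setminus\Sigma_0$ outside a large ball.

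A sector at $p$ has {\bf exponent} $\beta$ if its section by the sphere of centre $p$ and radius $r$ has length comparable to $r^\beta$ as $r\to0$. At infinity we use spheres centred at the origin and let $r\to\infty$.

\begin{corollary}\label{cor:explicit}
Two closed connected semialgebraic sets of dimension at most two are inner lipeomorphic if and only if there is a homeomorphism between them which preserves the exponents of all sectors, at all points and at infinity.
\end{corollary}

\begin{proof}
By the coarea formula, the part of a sector of exponent $\beta$ between the radii $r$ and $Cr$ has area comparable to $r^{\beta+1}$, for each $C>1$. An inner lipeomorphism changes areas by a bounded factor. The same is true of the distance to $p$ near $p$, and of the norm near infinity, since these are comparable to inner distances to a fixed point. So inner lipeomorphisms preserve exponents.

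Conversely, let $H\colon X\to Y$ be a homeomorphism preserving exponents. By the first part and Lemma \ref{lem:model}, we may assume that $X$ and $Y$ are LNE. Extend $H$ to $\widehat X\to\widehat Y$. In the sphere, an exponent $\beta$ at infinity becomes $2-\beta$.

Let $p\in\widehat X$, and let $V,V'$ be the links at $p$ and $H(p)$. If $\tord(x,y)>1$ in $V$, then $x$ and $y$ are joined in $V$ by a segment of length $\asymp|x-y|$. Indeed, the LNE property gives a path of such length in $\widehat X$, and by \eqref{eq:cone} its image under $\pi_t$ has comparable length. The same holds in $V'$.

Let $h\colon V\to V'$ be a semialgebraic homeomorphism which is affine in the length on each sector, and which acts like $H$ on the half-branches of $\Sigma_0$, the wings and the oriented sectors. Corresponding sectors have lengths of the same order, so $h$ preserves $\tord$. By Lemma \ref{lem:arcs}, it comes from a lipeomorphism of germs $g_p$.

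The half-branches of $\Sigma$ are those of $\Sigma_0$. Indeed, at an ordinary point outside $\Sigma_0$, the curve $L$ would be LNE with two half-branches, and the point would be smooth. The existence of the $g_p$ thus shows that $H$ preserves $\Sigma$ and the ordinary points, and we may choose the vertices so that $H$ preserves them too. By Theorem \ref{thm:local}(b), the $g_p$ induce isomorphisms of the codes at the vertices. These respect iii) and iv) of Definition \ref{def:global}, because they act like the homeomorphism $H$. Theorem \ref{thm:main} finishes the proof.
\end{proof}

When $\Sigma_0$ is finite, the sectors are the horns and tubes of \cite{FS}. In that case Corollary \ref{cor:explicit}, together with the topological classification of surfaces, gives back Theorem \ref{thm:FS}.

\end{document}
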